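\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{hyp}{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\de}{\,\mathrm d}
\newcommand{\ve}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}

\title[Orthogonal Mean-Field Spin Glasses]{Orthogonal Mean-Field Spin Glasses: General Spins, Spectral Outliers, and the Exact Critical Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the limiting free energy of the spin glass with Hamiltonian $\sigma^TJ\sigma$, where $J$ is orthogonally invariant. The result holds at every temperature, for every compactly supported spin distribution, and for bounded spectra with or without outliers. For Ising spins we also determine exactly when the quenched and annealed free energies agree, by a one-dimensional criterion involving the $R$-transform. For the Random Orthogonal Model this places the transition between $\beta=7.74$ and $\beta=7.746$, in agreement with the replica prediction. The main new tool is an inequality: the mean free energy of a Gaussian process with a transitive symmetry group is concave in its covariance.
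\end{abstract}

\maketitle

\section{Introduction}

Let $O$ be a Haar distributed element of $O(N)$, let $D=\mathrm{diag}(d_1,\dots,d_N)$ be independent of $O$, and put $J=ODO^T$. Given a compactly supported probability measure $P$ on $\R$ and an inverse temperature $\beta\ge0$, the {\it free energy} of the orthogonal mean-field spin glass is
\[
\Phi_N(\beta)=\frac1N\log\int\exp(\beta\,\sigma^TJ\sigma)\de P^{\otimes N}(\sigma).
\]
We speak of {\it Ising spins} when $P$ is uniform on $\{-1,1\}$. There are three standard examples.
\begin{enumerate}
\item[(a)] {\it The Sherrington--Kirkpatrick (SK) model}, where $J$ is a GOE matrix. Its free energy is given by the Parisi formula \cite{panchenko}, and equals the annealed value up to $\beta=1/2$ \cite{alr}.
\item[(b)] {\it The Random Orthogonal Model (ROM)} of Marinari, Parisi and Ritort \cite{mpr}, where the $d_i$ are $\pm1$ in equal proportions. Replica calculations predict a static transition at $1/(2\beta)\approx0.065$ \cite{cherrier,mpr}.
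\item[(c)] {\it The Gaussian Hopfield model} \cite{cherrier}, where $J$ is a Wishart matrix.
\end{enumerate}

For Ising spins and a general spectrum, Bhattacharya and Sen \cite{bs} proved that $\Phi_N(\beta)$ converges to the annealed value when $\beta$ is small enough. For the ROM they found numerically that their second moment argument reaches $\beta\approx2.7$. High temperature formulas with an external field were proved in \cite{fmww,fanwu}. A recent preprint of OpenAI \cite{oai} gives a variational formula at all temperatures. It treats $\pm1$ spins, with external fields, and assumes that the extreme eigenvalues converge to the edges of the limiting spectrum.

We go beyond these results in three ways. We obtain:
\begin{itemize}
\item[1.] the limiting free energy at all temperatures for every compactly supported $P$, with outlying eigenvalues allowed (Theorem \ref{main});
\item[2.] for Ising spins, the exact range of $\beta$ in which the formula of \cite{bs} is true (Theorem \ref{critical});
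\item[3.] the location of the transition in the ROM (Corollary \ref{cor:rom}).
\end{itemize}

\subsection{Main Results}
Our only assumption on the spectrum is the following. It is implied by the hypotheses of \cite{bs} and by those of \cite{oai}.

\begin{hyp}\label{hyp}
There are a probability measure $\mu$ and constants $\theta,C_0$ such that, in probability, $\frac1N\sum_i\delta_{d_i}\to\mu$ weakly and $\max_id_i\to\theta$, and such that $\mathbb P(\min_id_i\ge-C_0)\to1$.
\end{hyp}

The number $\theta$ may lie strictly above the support of $\mu$. The limiting free energy is built from a spectral functional and a spin functional.

\begin{defn}
Let $H_\mu(z)=\int(z-\lambda)^{-1}\de\mu(\lambda)$ and $H_{\max}=\lim_{z\downarrow\theta}H_\mu(z)\in(0,\infty]$. For $x>0$ put
\[
K(x)=\inf\{z>\theta:H_\mu(z)\le x\},\qquad R(x)=K(x)-\frac1x,\qquad I(\beta)=\frac12\int_0^{2\beta}R(x)\de x,
\]
and let $R(0)=\int\lambda\de\mu$. Let $\mathcal Q_\varrho$ be the set of nondecreasing $p:[0,1)\to[0,\varrho]$, which is compact in $L^1$. For $p\in\mathcal Q_\varrho$ put
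\[
\chi_p(r)=\varrho-r-\int_0^1(p(s)-r)_+\de s,\qquad V_\beta(p)=\beta\int_0^\varrho R(2\beta\chi_p(r))\de r .
\]
\end{defn}

Thus $R$ is the $R$-transform of $\mu$ on $[0,H_{\max})$ and equals $\theta-1/x$ afterwards. It is continuous and nondecreasing. The function $I$ is the limit of the free energy annealed over $O$ \cite{gm}. Differentiating $H_\mu(K(x))=x$ for $0<x<H_{\max}$ gives
\begin{equation}\label{Rfacts}
x^2R'(x)=1-\frac{x^2}{\int(K-\lambda)^{-2}\de\mu}\in[0,1],\qquad
\mathcal E(x):=(xR(x))'=\frac{\int\lambda(K-\lambda)^{-2}\de\mu}{\int(K-\lambda)^{-2}\de\mu}.
\end{equation}
The derivative $\mathcal E'$ is $-2K'$ times the covariance of $\lambda$ and $(K-\lambda)^{-1}$ under the law proportional to $(K-\lambda)^{-2}\mu$. Also $\mathcal E'(0)=2R'(0)$ is twice the variance of $\mu$. So $R'$ and $\mathcal E'$ are continuous and nonnegative on $[0,H_{\max})$, and positive unless $\mu$ is a point mass.

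\begin{defn}
Let $\mathcal H$ be the set of step functions $h=\sum_{j=0}^kh_j1_{[s_j,s_{j+1})}$ with $0=s_0<\dots<s_{k+1}=1$ and $0=h_{-1}\le h_0\le\dots\le h_k$. Let $\pi$ be a finite compactly supported measure on $\R^n$. Take independent standard Gaussian vectors $z_0,\dots,z_k$, write $z=\sum_j\sqrt{h_j-h_{j-1}}\,z_j$, and set
\begin{equation}\label{recursion}
X_k=\log\int e^{\tau\cdot z-h_k|\tau|^2/2}\de\pi(\tau),\qquad X_{j-1}=\frac1{s_j}\log\E_{z_j}e^{s_jX_j},\qquad \ell(\pi,h)=\E X_0 .
\end{equation}
For a compactly supported probability measure $\nu$ on $\R$ with second moment $\varrho$, define
\begin{gather*}
\ell_\nu(h)=\inf_w\Big\{\ell(e^w\nu,h)-\int w\de\nu\Big\},\qquad S_\nu(p)=\sup_{h\in\mathcal H}\Big\{\ell_\nu(h)+\frac12\int_0^1ph\Big\},\\
F_\nu(\beta)=\min_{p\in\mathcal Q_\varrho}\{S_\nu(p)+V_\beta(p)\},
\end{gather*}
where $w$ ranges over bounded measurable functions.
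\end{defn}

\begin{thm}\label{main}
Assume Hypothesis \ref{hyp}. For every compactly supported $P$ and every $\beta\ge0$,
\[
\Phi_N(\beta)\longrightarrow\sup_{\nu\ll P}\{F_\nu(\beta)-\KL(\nu|P)\}\qquad\text{in probability},
\]
where $\KL$ is relative entropy. For Ising spins the limit equals
\begin{equation}\label{ising}
F(\beta)=\min_{p\in\mathcal Q_1}\{S(p)+V_\beta(p)\},\qquad S(p)=\sup_{h\in\mathcal H}\Big\{\ell(P,h)+\frac12\int_0^1ph\Big\}.
\end{equation}
\end{thm}

When there are no outliers, \eqref{ising} is the formula of \cite{oai}. It is a minimization over functions, in general not a convex one. Our second theorem reduces the question of whether $F=I$ to an inequality between two explicit functions of one variable. With $Z$ standard Gaussian and $q\in[0,1]$, let
\begin{gather*}
\psi(t)=\E\log\cosh(t+\sqrt tZ)-\frac t2,\qquad \psi^*(q)=\sup_{t\ge0}\Big\{\frac{qt}2-\psi(t)\Big\},\\
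\Xi_\beta(q)=\beta\int_0^q\big[R(2\beta)-R(2\beta(1-r))\big]\de r=\beta qR(2\beta)-I(\beta)+I(\beta(1-q)).
\end{gather*}

\begin{thm}\label{critical}
Assume Hypothesis \ref{hyp}, take Ising spins, and let
\[
\beta_c=\sup\{\beta\ge0:\ \Xi_\beta(q)\le\psi^*(q)\text{ for all }q\in[0,1]\}.
\]
Then $F(\beta)=I(\beta)$ for $\beta\le\beta_c$, and $F(\beta)<I(\beta)$ for $\beta>\beta_c$. Moreover $0<\beta_c\le H_{\max}/2$.
\end{thm}

\begin{cor}\label{cor:rom}
In the ROM, $\Phi_N(\beta)$ converges to
\[
\frac14\Big(\sqrt{1+16\beta^2}-1-\log\frac{1+\sqrt{1+16\beta^2}}2\Big)
\]
if and only if $\beta\le\beta_c$, and $7.74\le\beta_c\le\sqrt{60}<7.746$.
\end{cor}

\subsection{Proof Outline and Connections to Concavity}
The proof of Theorem \ref{main} follows the plan of \cite{oai}. Integration by parts on $O(N)$ expresses the overlaps within the eigenspaces of $J$ in terms of the total overlap. A contact point argument, going back to Mourrat \cite{mourrat}, gives an upper bound. A cavity computation \cite{ass} gives a lower bound. We need these steps on other configuration spaces than the cube, so we prove them here and use no theorem of \cite{oai}.

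The two bounds match if the spin functional is concave in $h$. This is known for Ising spins, by work of Chen, Issa and Mourrat \cite{cim} and of Ho (see the references in \cite{oai}), and for Ising spins with prescribed magnetization \cite{bm,oai}. For general $P$, the function $\ell(P,\cdot)$ is not concave. We show that symmetry alone restores concavity.

\begin{ppn}\label{concave}
Let a group act transitively on a finite set $\mathcal X$. For an invariant positive semidefinite kernel $C$ on $\mathcal X$, let $g_C$ be a centered Gaussian process with covariance $C$. Then $C\mapsto\E\log\sum_{x\in\mathcal X}e^{g_C(x)}$ is concave on the set of invariant kernels.
\end{ppn}

We apply this to the set of configurations with a given empirical law, on which permutations act transitively. The same constraint and the functional $\ell_\nu$ are used for Gaussian models by Chen, Ho and Issa \cite{chi}, building on \cite{ho}. They derive overlap concentration from a log-concavity property due to Aronow and Lopatto, which relies on Gaussian disorder. Our proof of Proposition \ref{concave} is an instance of the matrix-valued Brascamp--Lieb method of Raufi \cite{raufi} and Cordero-Erausquin \cite{cordero}.

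For Theorem \ref{critical} we show that the minimizer in \eqref{ising} can leave $p=0$ only continuously in $L^1$. It then suffices to expand the functional near $p=0$.

\subsection{Organization}
Section \ref{sec:examples} applies Theorem \ref{critical} to the three examples. Section \ref{sec:proofs} proves Proposition \ref{concave} and the two theorems.

\section{Examples}\label{sec:examples}
The spins in this section are Ising. We use the following bounds, which are proved in Section \ref{sec:critical}:
\begin{equation}\label{psibounds}
\frac{q^2}4\le\psi^*(q)<\frac{-q-\log(1-q)}2\qquad(0<q<1).
\end{equation}
Note also that $\Xi_\beta(0)=\Xi_\beta'(0)=0$ and $\Xi_\beta''(q)=2\beta^2R'(2\beta(1-q))$. If $R$ is convex on $[0,H_{\max})$, then \eqref{Rfacts} gives $\Xi_\beta''\le1/2$ for $2\beta<H_{\max}$, and therefore $\beta_c=H_{\max}/2$.

\subsection{The SK Model}
For the semicircle law $R(x)=x$ on $[0,H_{\max})$. Hence $\beta_c=(\theta-\sqrt{\theta^2-4})/4$ for any $\theta\ge2$. The case $\theta=2$ gives the classical value $1/2$.

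\subsection{The Random Orthogonal Model}
Here $H_{\max}=\infty$ and $R(x)=(\sqrt{1+4x^2}-1)/(2x)$.

\begin{proof}[Proof of Corollary \ref{cor:rom}]
Put $u=2\beta R(2\beta)=\frac12(\sqrt{1+16\beta^2}-1)$. Then $2I(\beta)=u-\frac12\log(1+u)$, which is the stated formula. Write $\psi(t)=t/2-\log2+\Lambda(t)$ with $\Lambda(t)=\E\log(1+e^{-2t-2\sqrt tZ})$. Then
\begin{equation}\label{romcrit}
2\Xi_\beta(1-x)-2\psi^*(1-x)=\frac12\log\frac{1+u}{16}+\inf_{t\ge0}\big\{2\Lambda(t)-(u-t)x+2I(\beta x)\big\}.
\end{equation}
If $\beta>\sqrt{60}$, then $u>15$ and \eqref{romcrit} is positive at $x=0$. So $\beta_c\le\sqrt{60}$.

Now take $\beta=7.74$. Since $x^2R'(x)=\frac12(1-(1+4x^2)^{-1/2})\le\frac12$, we have $\Xi_\beta(q)\le\frac14(-q-\log(1-q))$. This is at most $q^2/4$ for $q\le2/3$. It remains to show that \eqref{romcrit} is nonpositive for $x\le1/3$.

We have $u\ge14.988$ and $\frac12\log\frac{1+u}{16}\le-0.00037$. A change of measure gives $\Lambda(t)=e^{-t/2}\E f(\sqrt tZ)$ with $f(y)=e^y\log(1+e^{-2y})$. Here $\int f=\pi$. The even part of $f$ is at most $\log2$, because the entropy of a Bernoulli($a$) variable is at most $2\log2\sqrt{a(1-a)}$. Therefore
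\[
2\Lambda(t)\le\min\{\sqrt{2\pi/t},\,2\log2\}\,e^{-t/2}.
\]
Choose $t$ as follows.
\[
\begin{array}{c|ccccc}
x&[0,\,0.00025]&[0.00025,\,0.003]&[0.003,\,0.04]&[0.04,\,0.2]&[0.2,\,1/3]\\\hline
t&14.988&14.5&10&4&1.5\\
2\Lambda(t)\le&0.000361&0.00047&0.0054&0.17&0.66
\end{array}
\]
We have $2I(\beta x)\le120x^2$, $2I(\beta/5)\le2$ and $2I(\beta/3)\le3.82$. With these bounds, the expression in braces in \eqref{romcrit} is below $0.00037$ at both ends of each interval. It is convex in $x$, so the same holds throughout.
\end{proof}

\subsection{Gaussian Hopfield Model}
Let $J=XX^T/N$, where $X$ is an $N\times\lfloor\lambda N\rfloor$ standard Gaussian matrix and $\lambda>0$. Then $H_{\max}=1/(1+\sqrt\lambda)$, and $R(x)=\lambda/(1-x)$ is convex on $[0,H_{\max})$. So $\beta_c=1/(2+2\sqrt\lambda)$, and $F(\beta)=-\frac\lambda2\log(1-2\beta)$ for $\beta\le\beta_c$.

\section{Proofs}\label{sec:proofs}
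Brackets $\langle\cdot\rangle$ denote Gibbs averages, superscripts label replicas, and $C$ denotes a constant independent of $N$.

\subsection{Proof of Proposition \ref{concave}}
Let $C_0,C_1$ be invariant kernels and $0<t<1$. Put
\[
v(x)=\big(\sqrt{1-t}\,C_0^{1/2}\delta_x,\ \sqrt t\,C_1^{1/2}\delta_x\big)\in\R^{\mathcal X}\oplus\R^{\mathcal X},\qquad \phi(t)=\E\log\sum_xe^{v(x)\cdot z},
\]
where $z$ is standard Gaussian. Let $\Cov$ be the covariance under the Gibbs weights proportional to $e^{v(x)\cdot z}$. For each $z$ it is an inner product on $\R^{\mathcal X}/\R1$. Consider the Hilbert space of maps $z\mapsto a(z)\in\R^{\mathcal X}/\R1$ with inner product $(a,b)=\E\Cov(a,b)$.

Let $g=\dot v\cdot z$, where the dot is the derivative in $t$. Each coordinate satisfies $\Cov(\ddot v_i,v_i)=-\Cov(\dot v_i,\dot v_i)$. Gaussian integration by parts therefore gives
\[
\phi''(t)=\|g\|^2+\E\langle\ddot v\cdot z\rangle=\|g\|^2-\|\nabla g\|^2,\qquad\text{where }\|\nabla g\|^2=\sum_i\|\partial_ig\|^2 .
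\]
We must show that $\|g\|\le\|\nabla g\|$.

Write $\bar a=a-\langle a\rangle$ and $\Theta_ia=\bar v_i\bar a$. For $a,b$ independent of $z$ we have $\partial_i\Cov(a,b)=\Cov(\Theta_ia,b)$. Hence the adjoint of $\partial_i$ is $\partial_i^*=-\partial_i+z_i-\Theta_i$, and
\[
[\partial_j,\partial_i^*]a=\delta_{ij}a+\Cov(v_i,v_j)\,a+\Cov(a,v_j)\,v_i .
\]
Let $\mathcal L=\sum_i\partial_i^*\partial_i$. For smooth compactly supported $a$, with $a_i=\partial_ia$, commuting the derivatives gives
\[
\|\mathcal La\|^2=\sum_{i,j}\|\partial_ja_i\|^2+\|\nabla a\|^2+\E\sum_{i,j}\big[\Cov(v_i,v_j)\Cov(a_i,a_j)+\Cov(a_i,v_j)\Cov(v_i,a_j)\big].
\]
The last sum equals $\frac12\big\langle\big(\sum_i[\bar v_i(x^1)\bar a_i(x^2)+\bar v_i(x^2)\bar a_i(x^1)]\big)^2\big\rangle$, so it is nonnegative. Thus $\|\nabla a\|\le\|\mathcal La\|$, and
\begin{equation}\label{dual}
(g,\mathcal La)\le\|\nabla g\|\,\|\mathcal La\| .
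\end{equation}

Suppose that $b$ is orthogonal to every such $\mathcal La$. By elliptic regularity $b$ is smooth and $\mathcal Lb=0$. Then $\|\nabla(\omega b)\|=\|\,|\nabla\omega|\,b\|$ for every scalar cutoff function $\omega$. Letting $\omega\uparrow1$ with $\sup|\nabla\omega|\to0$ shows that $b$ does not depend on $z$.

The group acts unitarily on our Hilbert space, by permuting $x$ and the coordinates of $z$ together, and it fixes $g$. The projection of $g$ onto the maps independent of $z$ is therefore an invariant element of $\R^{\mathcal X}/\R1$. By transitivity it is zero. So $g$ is a limit of elements $\mathcal La$, and \eqref{dual} gives $\|g\|\le\|\nabla g\|$. \qed

\subsection{Cascades and the Two Main Bounds}\label{sec:cascade}
Let $(v_\alpha)_{\alpha\in\mathbb N^k}$ be the Ruelle cascade with parameters $s_1,\dots,s_k$, and let $\alpha\wedge\alpha'$ be the depth of the last common ancestor. Put independent marks on the vertices, identically distributed at each depth. Let $X_k(\alpha)$ be a function of the marks on the path to $\alpha$, and suppose that the $X_j$ given by the recursion in \eqref{recursion} are finite. We use two standard facts \cite{bolthausen,panchenko}.
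\begin{itemize}
\item Given the root mark, $\log\sum_\alpha v_\alpha e^{X_k(\alpha)}-X_0$ is centered, with variance bounded in terms of the $s_j$.
\item Sample leaves with weights proportional to $v_\alpha e^{X_k(\alpha)}$ and average over all randomness. Their genealogy has the same law as without the tilt, so $\mathbb P(\alpha^1\wedge\alpha^2\ge j)=1-s_j$. Given the genealogy, the root mark keeps its law. The marks at depth $j$ are drawn with density $e^{s_j(X_j-X_{j-1})}$, independently on distinct branches.
\end{itemize}
In particular $\ell(\pi,h)=\E\log\sum_\alpha v_\alpha\int e^{\tau\cdot z_\alpha-h_k|\tau|^2/2}\de\pi$, where the Gaussian vectors $z_\alpha$ have covariance $h_{\alpha\wedge\alpha'}\Id$.

Every finite set $T\subset\R^n$ is given its uniform probability measure, and we write $\ell_T(h)=\ell(T,h)/n$. Call $T$ {\it spherical} if $|\tau|^2=n$ on $T$. Call it {\it transitive} if, in addition, a group of orthogonal maps acts transitively on it.

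\begin{lemma}\label{support}
Let $T$ be transitive and let $g,h\in\mathcal H$ be written on a common grid. For $s\in[s_j,s_{j+1})$, let $\varpi_h(s)$ be the mean of $\tau^1\cdot\tau^2/n$ given $\alpha^1\wedge\alpha^2=j$, under the averaged Gibbs measure of $\ell(T,h)$. Then
\[
\ell_T(g)\le\ell_T(h)-\frac12\int_0^1\varpi_h\,(g-h).
\]
\end{lemma}
\begin{proof}
On the $2^L$-ary tree of depth $k$, give the edges at depth $j$ independent centered Gaussian weights of variance $2s_j^{-2}L\log2$. Let $\xi_\alpha$ be their sum along the path to $\alpha$. The process $\xi_\alpha+\tau\cdot z_\alpha$ has a covariance that is affine in $h$. It is invariant under the symmetries of $T$ and of the tree. By Proposition \ref{concave},
\[
\E\log\sum_\alpha e^{\xi_\alpha}\int_Te^{\tau\cdot z_\alpha-nh_k/2}\de\tau-\E\log\sum_\alpha e^{\xi_\alpha}
\]
is concave in $h$. As $L\to\infty$, the genealogy of leaves sampled with weights proportional to $e^{\xi_\alpha}$ converges to that of the Ruelle cascade \cite{bk}. The displayed quantity is a continuous functional of the law of this genealogy \cite[Theorem 1.3]{panchenko}, so it tends to $n\ell_T(h)$. Thus $\ell_T$ is concave. By Gaussian integration by parts, its derivative at $h$ in the direction $g-h$ is $-\frac12\int\varpi_h(g-h)$.
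\end{proof}

By conditioning on $D$ and passing to subsequences, we may assume that $D$ is deterministic. For $T\subset\R^N$ put $\Gamma_N(T)=\frac1N\E\log\int_Te^{\beta\sigma^TJ\sigma}\de\sigma$. For bounded spins, a log partition function is $CN$-Lipschitz in $O$ for the Frobenius norm, and is unchanged if a column of $O$ changes sign. By concentration on $SO(N)$ \cite{gromov}, it is sub-Gaussian with variance proxy $CN$. So it is enough to study expectations. For $f:\mathcal H\to\R$ write
\[
\mathcal F(f)=\min_{p\in\mathcal Q_1}\Big\{\sup_{h\in\mathcal H}\Big[f(h)+\frac12\int ph\Big]+V_\beta(p)\Big\}.
\]

\begin{ppn}\label{bounds}
{\rm(a)} If $T_N\subset\R^N$ are spherical and $\ell_{T_N}\to f$ pointwise, then $\limsup\Gamma_N(T_N)\le\mathcal F(f)$.

{\rm(b)} If $T\subset\R^n$ is transitive and $T^{(N)}=T^{\lfloor N/n\rfloor}\times\{1\}^{N-n\lfloor N/n\rfloor}$, then $\liminf\Gamma_N(T^{(N)})\ge\mathcal F(\ell_T)$.
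\end{ppn}

\noindent{\it Reduction to finitely many eigenvalues.}
The quantity $\Gamma_N$ is nondecreasing in each $d_i$. Suppose that $\mu_\ve\to\mu$ weakly, with supports in a fixed compact set, and that $\theta_\ve\to\theta$. Then $K_\ve\to K$ pointwise. By monotonicity $R_\ve\to R$ locally uniformly, so the values of $\mathcal F$ converge. For (a), we may therefore round the spectrum upwards to a finitely supported law with largest atom $\theta+\ve$.

For (b) we first show that one top eigenvalue is as good as $2\ve N$ of them. Order the $d_i$ decreasingly and let $m=\lceil2\ve N\rceil$. Form $D'$ by replacing the top $m\times m$ block of $D$ with $d_1\Id$. For a unit vector $v\in\R^m$, form $D_v$ by replacing it with $-C_0\Id+(d_1+C_0)vv^T$. All the $D_v$ have the same spectrum, which is dominated by that of $D$. If $v$ runs over an $\ve$-net of size at most $(3/\ve)^m$, then $y^TD'y\le\max_vy^TD_vy+C\ve|y|^2$ for all $y$. Sub-Gaussian concentration now shows that replacing $D$ by $D'$ raises $\Gamma_N$ by at most $C\sqrt{\ve\log(3/\ve)}+o(1)$.

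Next, deleting a bounded number of coordinates changes the Hamiltonian by $O(\sqrt N)$. It leaves an orthogonally invariant matrix with interlacing eigenvalues. So we may assume that $N$ is a multiple of any given integer. We then round the spectrum downwards to a finitely supported law with rational weights and largest atom $\theta-\ve$.

After scaling $J$, it thus suffices to treat
\[
\beta=\tfrac12,\qquad J=\sum_{a=1}^d\lambda_a\Pi_a,\qquad \operatorname{rank}\Pi_a/N\to\rho_a>0,
\]
where the $\Pi_a$ are the projections of a Haar distributed orthogonal decomposition of $\R^N$. In (b) we may also assume that $n$ divides $N$, that $\operatorname{rank}\Pi_a=\rho_aN$, and that each $n\rho_a$ is an integer. Indeed, replacing $T$ by a power of itself does not change $\ell_T$.

In this setting $H_{\max}=\infty$. The functions $\gamma_a(x)=\rho_a/(K(x)-\lambda_a)$ are smooth on $[0,\infty)$ and vanish at $0$. They satisfy
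\begin{equation}\label{gamma}
\sum_a\gamma_a(x)=x,\qquad\gamma_a'=\frac{\rho_a(K-\lambda_a)^{-2}}{\sum_b\rho_b(K-\lambda_b)^{-2}},\qquad\gamma_a'(0)=\rho_a,\qquad\sum_a\lambda_a\gamma_a'=\mathcal E .
\end{equation}

\subsection{Overlaps in the Eigenspaces}
Let $Q_a^{ij}=\sigma^i\cdot\Pi_a\sigma^j/N$ and $Q=\sum_aQ_a$. Put $\kappa=\kappa_N=N^{3/4}$ and $\eta=N^{-1/8}$. For $m\le d$ let $Y_m(\sigma)=\kappa|\Pi_m\sigma|^2/N$. List the nonconstant monomials in $Q_1,\dots,Q_d$ by degree as $M_{d+1},M_{d+2},\dots$. Given $O$, let $Y_m$, $m>d$, be independent centered Gaussian processes with covariances $4^{-m}\kappa M_m$. For $t\in[0,1]$, $h$ on a fixed grid, and $u\in[1,2]^{\mathbb N}$, set
\[
\varphi_N(t,h,u)=\E\log\sum_\alpha v_\alpha\int_{T_N}\exp\Big(\frac t2\sigma^TJ\sigma+\sigma\cdot z_\alpha-\frac{Nh_k}2+\sum_mu_mY_m(\sigma)\Big)\de\sigma .
\]
For $u$ in $[0,3]^{\mathbb N}$ we have $|\partial_{u_m}\varphi_N|\le C2^{-m}\kappa$. So the perturbation changes $\varphi_N$ by $O(\kappa)=o(N)$. Let $\Delta_m\ge0$ be the centered second difference of $\varphi_N$ in $u_m$ with step $\eta$.

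For $p\in\mathcal Q_1$, the {\it cascade array of $p$} has diagonal $1$ and off-diagonal entries $p(U^{ij})$. Here $U$ is the ultrametric array with uniform entries that satisfies the Ghirlanda--Guerra identities. For a step function $p$ it is the overlap array of a finite Ruelle cascade.

\begin{lemma}\label{overlaps}
Consider a sequence of parameters $(t_N,h_N,u_N)$, with $h_N$ bounded, at which $\Delta_m=o(\kappa\eta)$ for every $m$. Along a subsequence, $t_N\to t$ and the overlap arrays converge in law under $\E\langle\cdot\rangle$. In the limit, $Q$ is the cascade array of some $p\in\mathcal Q_1$, and for all $i,j$, including $i=j$,
\begin{equation}\label{Qa}
Q_a^{ij}=\int_0^{Q^{ij}}\gamma_a'(t\chi_p(r))\de r .
\end{equation}
\end{lemma}

\begin{proof}
The log partition function $\log Z$ satisfies $\E|\log Z-\varphi_N|\le C\sqrt N$. This follows from the first cascade fact, Gaussian concentration, and concentration on $SO(N)$ for the conditional mean given $O$. For any constant $c$, Jensen's inequality gives
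\[
\eta\langle|Y_m-c|\rangle\le\log2+\max_\pm\{\log Z(u_m\pm\eta)-\log Z(u_m)\mp\eta c\}.
\]
Choose $c$ so that both terms in the maximum have mean $\Delta_m/2$. Then
\[
\E\langle|Y_m-c|\rangle\le(\Delta_m+C\sqrt N)/\eta=o(\kappa).
\]
For $m\le d$ this says that the limiting self-overlaps are constants $q_a$. For $m>d$, Gaussian integration by parts turns it into the Ghirlanda--Guerra identities for the vector array $(Q_a)_a$. By Panchenko's ultrametricity and synchronization theorems \cite{panchenko,multi}, such an array has the form $Q_a^{ij}=p_a(U^{ij})$ for $i\ne j$, with nondecreasing $p_a:[0,1)\to[0,q_a]$. Let $p=\sum_ap_a$.

Replacing $\lambda_a$ by $t\lambda_a$ replaces $\gamma_a'(x)$ by $\gamma_a'(tx)$, so we write the rest of the proof for $t=1$. Fix $a\neq b$ and let $\tilde\sigma=O^T\sigma$. For coordinates $i$ in block $a$ and $j$ in block $b$, let $\mathcal D_{ij}$ be the infinitesimal rotation with $\mathcal D_{ij}\tilde\sigma_i=\tilde\sigma_j$ and $\mathcal D_{ij}\tilde\sigma_j=-\tilde\sigma_i$. It maps $\frac12\sigma^TJ\sigma$ to $(\lambda_a-\lambda_b)\tilde\sigma_i\tilde\sigma_j$.

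Let $\phi$ be a smooth function of $Q^{12}$. By Haar invariance, $\mathcal D_{ij}\E[\langle\phi\,\tilde\sigma_i^1\tilde\sigma_j^2\rangle\,|\,O]$ has mean zero. Sum over $i,j$ and divide by $N^2$. The operator $\sum_{i,j}\tilde\sigma_i^1\tilde\sigma_j^2\mathcal D_{ij}$ maps each overlap to $O(N)$. So, by the Gaussian interpolation formula, the perturbation contributes $O(\kappa/N)$. In the limit,
\[
\E\,\phi\,(\rho_bQ_a^{12}-\rho_aQ_b^{12})=(\lambda_a-\lambda_b)\,\E\,\phi\,(q_aQ_b^{12}+q_bQ_a^{12}-2Q_a^{13}Q_b^{23}).
\]
The same computation with $\langle\tilde\sigma_i^1\tilde\sigma_j^1\rangle$ gives
\begin{equation}\label{ward1}
\rho_bq_a-\rho_aq_b=(\lambda_a-\lambda_b)\Big(q_aq_b-\int_0^1p_ap_b\Big).
\end{equation}
Given $U^{12}=s$, the pair $(U^{13},U^{23})$ has density $\frac12$ on each of the segments $\{(r,r):r<s\}$, $\{(r,s):r>s\}$ and $\{(s,r):r>s\}$. It has mass $s/2$ at $(s,s)$. Put $x_a(s)=q_a-sp_a(s)-\int_s^1p_a\ge0$. Then, for almost every $s$,
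\begin{equation}\label{ward2}
\rho_bp_a-\rho_ap_b=(\lambda_a-\lambda_b)c,\qquad c(s)=x_ap_b+x_bp_a+sp_ap_b-\int_0^sp_ap_b .
\end{equation}
Here we used that both sides are constant on intervals where $p$ is constant. We also have
\[
q_aq_b-\int_0^1p_ap_b-sc(s)-\int_s^1c=x_a(s)x_b(s).
\]
For smooth paths this holds at $s=1$, and both sides have derivative $-s(x_ap_b'+x_bp_a')$. The general case follows by approximation. Combining it with \eqref{ward1} and \eqref{ward2} gives
\[
\rho_bx_a-\rho_ax_b=(\lambda_a-\lambda_b)x_ax_b .
\]
So either all $x_a(s)$ vanish, or they are all positive and $\lambda_a+\rho_a/x_a(s)$ does not depend on $a$. Since $\sum_ax_a(s)=\chi_p(p(s))$, in both cases $x_a(s)=\gamma_a(\chi_p(p(s)))$.

Let $s\downarrow0$ in \eqref{ward2} and use \eqref{gamma}. This gives $p_a(0+)=\gamma_a'(\chi_p(0))\,p(0+)$. Since $\mathrm dx_a=-s\de p_a$, the pair $(q_a,p_a)$ is determined by $x_a$ and $p_a(0+)$. The pair defined by \eqref{Qa} has these same data, because $-\chi_p'$ is the distribution function of $p$. This proves \eqref{Qa}.
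\end{proof}

\subsection{Proof of Proposition \ref{bounds}(a)}
Any $p\in\mathcal Q_1$ can be approximated from below by step functions with maximum less than $1$. Doing so does not increase the supremum over $h$, and $V_\beta$ is continuous. So fix such a step function $p$, and fix $\ve>0$. Maximize
\[
\frac{\varphi_N(t,h,u)}N+\frac12\int ph-V_{t/2}(p)-\ve t-\frac{A\kappa}N\sum_m2^{-m}\Big(u_m-\frac32\Big)^2
\]
over $t\in[0,1]$, $u\in[1,2]^{\mathbb N}$, and $h\in\mathcal H$ on the grid of $p$.

Using $\sigma\cdot z_j\le\sqrt N|z_j|$ and Gaussian concentration in \eqref{recursion}, we get $\ell_{T_N}(h)\le(k+1)\sqrt{h_k}-\frac12\int h$. Also $\varphi_N/N\le\ell_{T_N}(h)+C$. Since $\max p<1$, maximizers exist and their $h$-components are bounded uniformly in $N$. If the constant $A$ is large, they satisfy $|u_m-3/2|\le1/4$ for all $m$. Maximality then gives $\Delta_m\le2A\kappa\eta^2$. So Lemma \ref{overlaps} applies at the maximizers.

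Suppose that $t_N>0$ along a subsequence, and let $t$ and $p^*$ be the limits given by that lemma. We may always increase $h$ in the direction $1_{[s_j,1)}$. Hence
\[
\int_{s_j}^1p\le\E\langle Q^{12}1\{\alpha^1\wedge\alpha^2\ge j\}\rangle .
\]
The event on the right has probability $1-s_j$, and $p^*$ is the limiting quantile function of $Q^{12}$. So $\int_s^1p\le\int_s^1p^*$ at the grid points. Between grid points the left side is linear and the right side is concave, so the inequality holds for all $s$. Since $\int(p-r)_+=\max_s\int_s^1(p-r)$, we get $\chi_{p^*}\le\chi_p$. By \eqref{gamma}, \eqref{Qa} and the monotonicity of $\mathcal E$,
\[
\frac{\partial_t\varphi_N}N\to\frac12\sum_a\lambda_aq_a=\frac12\int_0^1\mathcal E(t\chi_{p^*})\le\frac12\int_0^1\mathcal E(t\chi_p)=\partial_tV_{t/2}(p).
\]
But maximality at $t_N>0$ requires $\partial_t\varphi_N/N\ge\partial_tV_{t/2}(p)+\ve$ at $t_N$. This is a contradiction.

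Thus $t_N=0$ for large $N$. Comparing the maximum with the value at $t=1$, $h=0$ gives
\[
\Gamma_N(T_N)\le\sup_h\Big\{\ell_{T_N}(h)+\frac12\int ph\Big\}+V_{1/2}(p)+\ve+o(1),
\]
where $h$ ranges over a fixed compact set of paths on the grid. The $\ell_{T_N}$ are uniformly Lipschitz, so they converge to $f$ uniformly on this set. \qed

\subsection{Proof of Proposition \ref{bounds}(b)}
Take $T_N=T^{N/n}$, $t=1$ and $h=0$, and write $\varphi_N(u)$. Let $N'=N+n$. A configuration of size $N'$ is $\hat\sigma=(\sigma,\tau)$ with $\tau\in T$.

\medskip\noindent{\it Step 1: coupling the two sizes.}
Let $\Pi_a'$ be the projections in dimension $N'$, and let $e_1,\dots,e_n$ be the last $n$ basis vectors. The space $\mathcal K$ spanned by all the $\Pi_a'e_i$ has dimension $dn$. It contains the $e_i$ and is invariant under each $\Pi_a'$. Let $\Pi_a^\circ$ be the part of $\Pi_a'$ acting on $\mathcal K^\perp\subset\R^N$.

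Apply the Gram--Schmidt procedure to the $e_i$, followed by the $\Pi_a'e_i$ with $a<d$. This gives an orthonormal basis $(w_l)$ of $\mathcal K\cap\R^N$. Split its indices into fixed sets $\mathcal I_a$ of sizes $(1-\rho_a)n$, and put
\[
\Pi_a=\Pi_a^\circ+\sum_{l\in\mathcal I_a}w_lw_l^T,\qquad y=(w_l\cdot\sigma)_l\in\R^{(d-1)n}.
\]
Then $\Pi_a$ has rank $\rho_aN$. The construction is equivariant under $O(N)$. So $(\Pi_a)$ is a Haar decomposition, and given $(\Pi_a)$ the families $(w_l)_{l\in\mathcal I_a}$ are independent uniform orthonormal frames in the ranges of the $\Pi_a$.

The numbers $e_i\cdot\Pi_a'e_j$ have mean $\rho_a\delta_{ij}$ and variance $O(1/N)$. So the matrix of $J'=\sum_a\lambda_a\Pi_a'$ on $\mathcal K$, in the basis $(w,e)$, converges in probability to a deterministic matrix
\[
\begin{pmatrix}\mathsf J&\mathsf b\\ \mathsf b^T&R(0)\Id\end{pmatrix}.
\]
This matrix has each $\lambda_a$ as an eigenvalue of multiplicity $n$. The lower right block of its resolvent at $z$ is $H_\mu(z)\Id$. Let $\mathsf J_0$ be diagonal with entry $\lambda_a$ on $\mathcal I_a$, and let $\mathsf E=\mathsf J-\mathsf J_0$. Taking Schur complements at $z=K(x)$ gives
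\begin{equation}\label{schur}
\mathsf b^T(K-\mathsf J)^{-1}\mathsf b=(R(x)-R(0))\Id,\qquad\frac{\det(K-\mathsf J)}{\det(K-\mathsf J_0)}=\Big[x\prod_a(K-\lambda_a)^{\rho_a}\Big]^n .
\end{equation}

Let $W_N$ be the Hamiltonian of size $N'$ minus that of size $N$, both without their Gaussian perturbations. Then
\[
|W_N-W|\le\ve_N(1+|y|^2),\qquad W=\tfrac12y^T\mathsf Ey+y^T\mathsf b\,\tau+\tfrac n2R(0),
\]
where $\ve_N$ is bounded and tends to $0$ in probability.

Let $G'$ be the Gibbs measure of size $N'$. Let $G$ be the Gibbs measure of size $N$, times the uniform law of $\tau$. We claim that
\begin{equation}\label{moments}
\E\,G(|y|^4)\le C,\qquad\E\,G'(|y|^2)\le C .
\end{equation}
The first bound holds because $G$ is independent of the frames given $(\Pi_a)$. For the second, outside an event of probability $O(1/N)$ the matrices $(e_i\cdot\Pi_a'e_j)_{i,j}$ are at least $\frac12\rho_a\Id$. In that case $|y|^2\le C\sum_{a,i}(e_i\cdot\Pi_a'\hat\sigma)^2$. The last sum has mean $n$, because the blocks of $n$ coordinates are exchangeable. On the exceptional event we use $|y|^2\le N$.

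\medskip\noindent{\it Step 2: comparing the perturbations.}
Let $Q_a^\circ=\sigma^1\cdot\Pi_a^\circ\sigma^2/N'$. In each system, the $a$-th overlap is $Q_a^\circ$ plus a positive semidefinite kernel with diagonal at most $C(1+|y|^2)/N$. By the Schur product theorem, each Gaussian perturbation is then the sum of two independent processes. The first is common to both systems and has covariance $\kappa_N\sum_{m>d}4^{-m}u_m^2M_m(Q^\circ)$. The second, $\delta$, has variance at most $C\kappa(1+|y|^2)/N$.

Suppose that a random measure $G_0$ is tilted by $e^\delta$ to give $G_1$, where $\delta$ is an independent centered Gaussian process. Jensen's inequality and integration by parts give
\[
\E\log G_0(e^\delta)\ge0,\qquad\E\log G_0(e^\delta)+\E\KL(G_1|G_0)=\E\,G_1(\delta)\le\E\,G_1(\operatorname{Var}\delta).
\]
Let $G^\circ$ be $G$ with its $\delta$ removed, and let $G^\circ_{W_N}$ be its tilt by $e^{W_N}$. By \eqref{moments}, uniformly in $u$,
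\begin{equation}\label{compare}
\E\KL(G|G^\circ)+\E\KL(G'|G^\circ_{W_N})\to0,\qquad\varphi_{N'}-\varphi_N=\E\log G^\circ(e^{W_N})+o(1).
\end{equation}
Moreover $\log G^\circ(e^{W_N})\ge G(W_N)-\KL(G|G^\circ)$. So the negative parts of $\log G^\circ(e^{W_N})$ are uniformly integrable, and $\varphi_{N'}-\varphi_N\ge-C$.

Now let the $u_m$ be independent and uniform on $[1,2]$. The bound on $\partial_{u_m}\varphi_N$ gives $\E_u\sum_m\Delta_m\le C\kappa\eta^2$. So $\sum_m\Delta_m\le\kappa\eta^{3/2}$ with probability tending to one. By telescoping, $n\liminf\Gamma_N\ge\liminf\E_u(\varphi_{N'}-\varphi_N)$. The increments are bounded below, so we can choose a subsequence and points $u_N$ to which Lemma \ref{overlaps} applies and for which
\begin{equation}\label{ASS}
n\liminf\Gamma_N\ge\lim\E\log G^\circ(e^{W_N}).
\end{equation}
Let $p$ be the path given by that lemma. Let $\mathsf A(x)=(K(x)-\mathsf J_0)^{-1}$, the diagonal matrix with entries $\gamma_a(x)/\rho_a$. Projections onto uniform frames are asymptotically Gaussian. So under $G$, and hence under $G^\circ$, the array $(Q^{ij},y^i,\tau^i)$ converges in law. In the limit, $Q$ is the cascade array of $p$ and the $\tau^i$ are independent and uniform. Given $Q$, the $y^i$ are centered Gaussian with covariances $\int_0^{Q^{ij}}\mathsf A'(\chi_p(r))\de r$.

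\medskip\noindent{\it Step 3: an exact computation on a cascade.}
Let $\bar p$ be a step function with values $r_0\le\dots\le r_k<1$. Put $\chi=\chi_{\bar p}$, $\zeta=-\chi'$ and $\mathsf C_r=\mathsf A'(\chi(r))$. Let $\mathrm dy_r=\mathsf C_r^{1/2}\mathrm dB_r$ with $y_0=0$, where $B$ is a Brownian motion. Mark the root with a copy of this process on $[0,r_0]$. Mark each vertex of depth $j$ with a copy of its increments on $[r_{j-1},r_j]$.

Let $\bar G$ choose $\alpha$ with weight $v_\alpha$, fresh increments on $[r_k,1]$, and a uniform $\tau$. Set $y=y_1$, and give two replicas the overlap $r_{\alpha^1\wedge\alpha^2}$. As $\bar p\to p$ in $L^1$, the replica array of $\bar G$ converges to the limit found in Step 2.

Since $K>\max_a\lambda_a$, the matrix $K-\mathsf J$ is positive definite. So $\Id-\mathsf A\mathsf E$ is invertible on $[0,1]$, and $(K-\mathsf J)^{-1}=(\Id-\mathsf A\mathsf E)^{-1}\mathsf A$. Evaluate $\mathsf A$ at $\chi(r)$ and define
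\[
\mathsf M_r=\mathsf E(\Id-\mathsf A\mathsf E)^{-1},\qquad\mathsf L_r=\mathsf b^T(\Id-\mathsf A\mathsf E)^{-1}.
\]
Differentiating these definitions in $r$, and \eqref{schur} in $x$, gives
\begin{equation}\label{riccati}
\dot{\mathsf M}=-\zeta\mathsf{MCM},\quad\dot{\mathsf L}=-\zeta\mathsf{LCM},\quad\mathsf{LCL}^T=R'(\chi)\Id,\quad\tr(\mathsf{CM})=-n\chi R'(\chi).
\end{equation}
Let $\Psi$ be the solution, given by the Cole--Hopf recursion, of
\[
\partial_r\Psi+\tfrac12R'(\chi)\big(\tr\nabla^2\Psi+\zeta|\nabla\Psi|^2\big)=0,\qquad\Psi(1,z)=\log\int_Te^{\tau\cdot z}\de\tau .
\]
Its gradient and Hessian are an averaged Gibbs mean and covariance of $\tau$. They are therefore bounded uniformly in $\bar p$. By \eqref{riccati}, the function
\[
\mathcal U(r,y)=\frac12y^T\mathsf M_ry+\Psi(r,\mathsf L_ry)+\frac n2R(0)-\frac n2\int_r^1\chi R'(\chi)
\]
solves $\partial_r\mathcal U+\frac12\tr(\mathsf C\nabla^2\mathcal U)+\frac\zeta2\nabla\mathcal U^T\mathsf C\nabla\mathcal U=0$, with $\mathcal U(1,y)=\log\int_Te^W\de\tau$.

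The gradient of $\mathcal U$ grows linearly. So, by Bene\v s' criterion, $e^{\zeta\,\mathcal U(r,y_r)}$ is a true martingale on each interval where $\zeta$ is constant. Hence $X_j=\mathcal U(r_j,y_{r_j})$ solves the cascade recursion, and $\E\log\bar G(e^W)=\mathcal U(0,0)$.

Put $\bar h(r)=\int_0^rR'(\chi)$ and $h=\bar h\circ\bar p\in\mathcal H$. Then $\Psi(0,0)=n\ell_T(h)+\frac n2\bar h(1)$. Integration by parts gives
\[
\bar h(1)-\int\bar p\,h=\int_0^1\zeta\,(r\bar h)'\de r=\int_0^1\chi R'(\chi)+\int_0^1R(\chi)-R(0).
\]
Therefore
\begin{equation}\label{value}
\frac1n\E\log\bar G(e^W)=\ell_T(h)+\frac12\int\bar p\,h+V_{1/2}(\bar p).
\end{equation}

Let $\bar G_W$ be the tilt of $\bar G$ by $e^W$. By the second cascade fact and Girsanov's theorem, under $\E\bar G_W$ the path satisfies $\mathrm dy=\zeta\mathsf C\nabla\mathcal U\de r+\mathsf C^{1/2}\mathrm dB$. In particular
\begin{equation}\label{moments2}
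\E\,\bar G_W(|y|^4)\le C\qquad\text{uniformly in }\bar p .
\end{equation}
By \eqref{riccati}, the process $z_r=\mathsf L_ry_r$ satisfies $\mathrm dz=\zeta R'(\chi)\nabla\Psi\de r+R'(\chi)^{1/2}\mathrm dB'$ for a Brownian motion $B'$. This is also the tilted field of the model $\ell(T,h)$. The conditional mean of $\tau$ given the path up to time $r$ is the martingale $\nabla\Psi(r,z_r)$.

Put $\bar\varpi(r)=\E|\nabla\Psi(r,z_r)|^2/n$. Then $\bar\varpi(r_j)$ is the mean of $\tau^1\cdot\tau^2/n$ given $\alpha^1\wedge\alpha^2=j$ in both models, so $\varpi_h=\bar\varpi\circ\bar p$. By It\^o's formula and the Hessian bound, the functions $\bar\varpi$ are uniformly Lipschitz.

\medskip\noindent{\it Step 4: passing to the limit.}
Take a sequence $\bar p\to p$ along which $\bar\varpi$ converges uniformly to some $\varpi$. We claim that $\log G^\circ(e^{W_N})$ and $\log\bar G(e^W)$ have the same limit in law. We also claim that the tilted averages of any continuous $\phi(Q^{12},\tau^1,\tau^2)$ have the same limit.

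To see this, insert in each integral a continuous compactly supported cutoff $0\le\omega(y)\le1$ that equals $1$ for $|y|\le L$. With the cutoff, $W_N$ may be replaced by $W$. The normalizing constant and the unnormalized average of $\phi$ are then bounded random variables. Their joint moments are expectations of bounded continuous functions of the replica array. So they have the same joint limit law for the two sequences.

By \eqref{moments}, \eqref{compare} and \eqref{moments2}, the tilted mass of $\{|y|>L\}$ tends to zero in mean as $L\to\infty$, uniformly along both sequences. The normalizing constants are bounded away from zero in probability, because $y$ is tight before tilting. So the cutoff can be removed, and both claims follow.

We have $\log\bar G(e^W)\le\bar G_W(W)$. By \eqref{moments2}, the positive parts of these variables are uniformly integrable. Apply Fatou's lemma to both sequences and use \eqref{ASS} and \eqref{value}. This gives
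\begin{equation}\label{lower}
\liminf\Gamma_N\ge\limsup_{\bar p\to p}\Big\{\ell_T(h)+\frac12\int\bar p\,h\Big\}+V_{1/2}(p).
\end{equation}

The blocks are exchangeable under $\E\,G'^{\otimes2}$. So for continuous $\phi$, the mean of $(\tau^1\cdot\tau^2/n-Q^{12})\phi(Q^{12})$ under this measure tends to zero. By \eqref{compare} and the second claim, $\int(\varpi(p)-p)\phi(p)=0$. Thus $\varpi\circ p=p$, and $\varpi_h\to p$ in $L^1$. The paths $h$ are uniformly bounded. So Lemma \ref{support} gives, for every $g\in\mathcal H$,
\[
\ell_T(g)+\frac12\int pg\le\ell_T(h)+\frac12\int\bar p\,h+o(1).
\]
Insert this in \eqref{lower} and take the supremum over $g$. \qed

\subsection{Proof of Theorem \ref{main}}
Formula \eqref{ising} is Proposition \ref{bounds} with $T=\{-1,1\}$. For general $P$, let $T(\xi)$ be the set of rearrangements of a vector $\xi$. All coordinates below lie in a fixed compact interval.

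\begin{lemma}\label{types}
If the empirical law of $\xi_N\in\R^N$ tends to $\nu$, then $\ell_{T(\xi_N)}(h)\to\ell_\nu(h)$ for every $h\in\mathcal H$.
\end{lemma}
\begin{proof}
A version of this lemma appears in \cite{chi}. Suppose that two measures on $\R^n$ can be coupled within distance $\delta\sqrt n$. By Gaussian interpolation, their values of $\ell(\cdot,h)$ differ by at most $Ch_k\delta n$. So $\ell_{T(\xi)}(h)$ is Lipschitz in the empirical law for the Wasserstein distance $W_2$.

Also, rounding $\nu$ to a grid of mesh $\delta$ changes $\ell_\nu(h)$ by at most $Ch_k\delta$. In one direction, take $w$ constant on cells. In the other, replace $e^w$ by its $\nu$-average on each cell, which can only increase $\int w\de\nu$. We may therefore assume that $\nu$ has finite support and that $\xi_N$ takes its values there.

For a law $\nu'$ on this support, let $g(\nu')$ be the limit of $\frac1N\ell(\nu^{\otimes N}|_{T(\xi)},h)$ as the empirical law of $\xi$ tends to $\nu'$. The functional $\ell$ is monotone in the measure and additive over products. So superadditivity, the Lipschitz bound and Stirling's formula show that $g$ is well defined, continuous and concave. They also show that $g(\nu)=\lim\ell_{T(\xi_N)}(h)$.

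By induction in \eqref{recursion}, $e^{s_{j+1}X_j}$ is subadditive in $\pi$. There are polynomially many sets $T(\xi)$, and $X_0$ is $C\sqrt N$-Lipschitz in $z_0$. Splitting $(e^w\nu)^{\otimes N}$ over these sets and using Gaussian concentration, we get
\[
\ell(e^w\nu,h)=\max_{\nu'}\Big\{g(\nu')+\int w\de\nu'\Big\}.
\]
Convex duality now gives $g(\nu)=\ell_\nu(h)$.
\end{proof}

We next show that $\Gamma_N(T(\xi_N))\to F_\nu(\beta)$. Since $\|J\|$ is bounded, $\Gamma_N(T(\xi))$ is $W_2$-Lipschitz in the empirical law of $\xi$, uniformly in $N$. The case $\nu=\delta_0$ is therefore trivial. Otherwise, by scaling, we may assume that $\varrho=1$ and $|\xi_N|^2=N$. The upper bound then follows from Proposition \ref{bounds}(a) and Lemma \ref{types}.

For the lower bound, choose $\xi_n'\in\R^n$ with $|\xi_n'|^2=n$, with at most $\sqrt n$ distinct coordinates, and with empirical law tending to $\nu$. The set $T_n=T(\xi_n')$ is transitive. The set $T_n^{(N)}$ lies in a single rearrangement class. By the usual bounds on multinomial coefficients, it fills a fraction at least $(n+1)^{-N/\sqrt n}e^{-o(N)}$ of that class. Proposition \ref{bounds}(b) and the Lipschitz bound give
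\[
\liminf_N\Gamma_N(T(\xi_N))\ge\liminf_n\mathcal F(\ell_{T_n})\ge F_\nu(\beta).
\]
For the last inequality, take a convergent subsequence of minimizers, apply Lemma \ref{types} for each fixed $h$, and then take the supremum over $h$.

It follows that $F_\nu$ is $W_2$-Lipschitz in $\nu$, and that the convergence is uniform in $\nu$. If $P$ has finite support, split the partition function into its polynomially many rearrangement classes. Stirling's formula and concentration then give the theorem.

For general $P$, round the spins to a grid of mesh $\delta$. This changes $\Phi_N$ and each $F_\nu$ by $O(\delta)$. Rounding does not increase $\KL(\nu|P)$, and every law on the grid with finite relative entropy has a lift with the same relative entropy. So the supremum also changes by $O(\delta)$. Let $\delta\to0$. \qed

\begin{remark}
Products of rearrangement classes are again transitive. So the same proof applies when the sites are divided into finitely many groups with different priors, for instance because of an external field. The supremum is then over one law $\nu$ per group, and $\ell_\nu$, $\varrho$ and $\KL$ are replaced by their averages weighted by the group proportions.
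\end{remark}

\subsection{Proof of Theorem \ref{critical}}\label{sec:critical}
Let $\mathrm dy_t=\tanh y_t\de t+\mathrm dB_t$ with $y_0=0$. Then $y_t$ has the law of $t+\sqrt tZ$ multiplied by a random sign, and $\tanh y_t$ is a martingale. By It\^o's formula,
\[
m(t):=2\psi'(t)=\E\tanh^2y_t=\E\tanh(t+\sqrt tZ).
\]
This function increases continuously from $0$ to $1$, and $m(t)\le t$. The number $1-m(t)$ is the minimal mean square error for estimating a random sign in Gaussian noise at signal-to-noise ratio $t$. For $t>0$ it is strictly less than the error $1/(1+t)$ of the best linear estimator. Since $(\psi^*)'=m^{-1}/2$, these two bounds give \eqref{psibounds}.

For small $\beta$ we have $\Xi_\beta(q)\le C\beta^2q^2$, so $\beta_c>0$. If $2\beta>H_{\max}$, then $\Xi_\beta(q)=\frac12(-q-\log(1-q))>\psi^*(q)$ for small $q>0$. So $\beta_c\le H_{\max}/2$. Finally $S(0)=0$ and $V_\beta(0)=I(\beta)$, so $F\le I$.

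\begin{lemma}\label{entropy}
For every $p\in\mathcal Q_1$, $S(p)\ge\int_0^1\psi^*(p(s))\de s$.
\end{lemma}
\begin{proof}
Let $\zeta$ be the distribution function of $h\in\mathcal H$. The control representation of Auffinger and Chen \cite{ac} states that, for every adapted $u$ with $|u|\le1$,
\[
\ell(P,h)+\frac{h_k}2\ge\E\Big[\log\cosh\Big(B_{h_k}+\int_0^{h_k}\zeta u\Big)-\frac12\int_0^{h_k}\zeta u^2\Big].
\]
Take $u=\tanh y$. The argument of $\log\cosh$ is then $y_{h_k}-\int(1-\zeta)u$. Bound $\log\cosh$ from below by its tangent at $y_{h_k}$, and use $\E u_{h_k}u_t=m(t)$. This gives
\[
\ell(P,h)\ge\int_0^{h_k}\Big(\frac12-(1-\zeta)-\frac\zeta2\Big)m\de t=-\int_0^{h_k}(1-\zeta)\psi'\de t=-\int_0^1\psi(h(s))\de s .
\]
For a step function $p<1$, choose $h=m^{-1}\circ p$. For general $p$, approximate from below and use that $S$ is monotone.
\end{proof}

\noindent{\it The case $\beta>\beta_c$.}
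There is $q$ with $\Xi_\beta(q)>\psi^*(q)$. Since $\Xi_\beta$ is continuous and $\psi^*$ is nondecreasing, we may take $q=m(t)<1$. Let $s=1-\ve$ and $h=t1_{[s,1)}$. Then
\[
\ell(P,h)=\frac1s\log\E\cosh^s(\sqrt tZ)-\frac t2=-\ve\psi(t)+o(\ve).
\]
On any refinement of the grid, $\varpi_h=q_\ve1_{[s,1)}$, where
\[
q_\ve=\frac{\E[\tanh^2(\sqrt tZ)\cosh^s(\sqrt tZ)]}{\E\cosh^s(\sqrt tZ)}\to q .
\]
Take $p=\varpi_h$. By Lemma \ref{support}, the supremum defining $S(p)$ is attained at $h$. So $S(p)=\ve\psi^*(q)+o(\ve)$. On the other hand,
\[
V_\beta(p)=I(\beta(1-q_\ve))+\frac{I(\beta(1-\ve q_\ve))-I(\beta(1-q_\ve))}{1-\ve}=I(\beta)-\ve\,\Xi_\beta(q)+o(\ve).
\]
For small $\ve$ this gives $F(\beta)<I(\beta)$.

\medskip\noindent{\it The case $\beta\le\beta_c$.}
If $\mu$ is a point mass, then $V_\beta\equiv I(\beta)$ for $2\beta\le H_{\max}$, and the claim follows from $S\ge0$. Assume that it is not. Let $\beta_*$ be the supremum of the $\beta$ such that $F=I$ on $[0,\beta]$. By continuity it suffices to rule out $\beta_*<\beta_c$.

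Suppose that $\beta_*<\beta_c$. For $2\beta<H_{\max}$ we have
\begin{equation}\label{mono}
\partial_\beta\Xi_\beta(q)=\int_0^q\big[\mathcal E(2\beta)-\mathcal E(2\beta(1-r))\big]\de r\ge\beta q^2\min_{[0,2\beta]}\mathcal E' .
\end{equation}
So $\Xi_{\beta'}\le\psi^*$ for any $\beta'\in(\beta_*,\beta_c)$. Fix such a $\beta'$. Choose $\beta_n\downarrow\beta_*$ with $F(\beta_n)<I(\beta_n)$, and let $p_n$ be minimizers in \eqref{ising}. Along a subsequence $p_n\to p_*$ in $L^1$. Since $S$ is lower semicontinuous, $p_*$ is a minimizer at $\beta_*$.

We claim that $p_*=0$. If $\beta_*=0$, then $S(p_*)=0$, and the claim follows from Lemma \ref{entropy} and \eqref{psibounds}. Suppose that $\beta_*>0$. The function $F$ is convex, being a limit of free energies. The differentiable functions $I(\beta)$ and $S(p_*)+V_\beta(p_*)$ both touch it from above at $\beta_*$. So their derivatives agree there:
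\[
\int_0^1\mathcal E(2\beta_*(1-r))\de r=\int_0^1\mathcal E(2\beta_*\chi_{p_*}(r))\de r .
\]
Since $\mathcal E$ is strictly increasing and $\chi_{p_*}(r)\le1-r$, this forces $\chi_{p_*}(r)=1-r$. That is, $p_*=0$.

Consequently $\delta_n(r)=1-r-\chi_{p_n}(r)=\int(p_n-r)_+$ tends to zero uniformly. The function $R'$ is continuous and positive on $[0,2\beta']$. Hence
\[
I(\beta_n)-V_{\beta_n}(p_n)=(1+o(1))\int_0^1\Xi_{\beta_n}''(r)\delta_n(r)\de r=(1+o(1))\int_0^1\Xi_{\beta_n}(p_n(s))\de s .
\]
By \eqref{mono} and the bound $\Xi_{\beta_n}(q)\le Cq^2$, there is $c>0$ such that $(1+c)\Xi_{\beta_n}\le\Xi_{\beta'}\le\psi^*$ for large $n$. Lemma \ref{entropy} then gives $I(\beta_n)-V_{\beta_n}(p_n)\le S(p_n)$ for large $n$. This contradicts $F(\beta_n)<I(\beta_n)$. \qed

\begin{thebibliography}{99}
\bibitem{alr} M. Aizenman, J. L. Lebowitz and D. Ruelle, Some rigorous results on the Sherrington--Kirkpatrick spin glass model, {\it Comm. Math. Phys.} 112, 3--20, 1987.
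\bibitem{ass} M. Aizenman, R. Sims and S. L. Starr, Extended variational principle for the Sherrington--Kirkpatrick spin-glass model, {\it Phys. Rev. B} 68, 214403, 2003.
\bibitem{ac} A. Auffinger and W.-K. Chen, The Parisi formula has a unique minimizer, {\it Comm. Math. Phys.} 335, 1429--1444, 2015.
\bibitem{bs} B. B. Bhattacharya and S. Sen, High temperature asymptotics of orthogonal mean-field spin glasses, arXiv:1507.05067, 2015.
\bibitem{bolthausen} E. Bolthausen and A.-S. Sznitman, On Ruelle's probability cascades and an abstract cavity method, {\it Comm. Math. Phys.} 197, 247--276, 1998.
\bibitem{bm} J. Boursier and J.-C. Mourrat, Free energy of non-convex multi-species Ising spin glasses with external fields, arXiv:2610.18350, 2026.
\bibitem{bk} A. Bovier and I. Kurkova, Derrida's generalised random energy models 1: models with finitely many hierarchies, {\it Ann. Inst. H. Poincar\'e Probab. Statist.} 40, 439--480, 2004.
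\bibitem{chi} H.-B. Chen, F.-H. Ho and V. Issa, Free energy of non-convex vector spin glasses, arXiv:2610.18744, 2026.
\bibitem{cim} H.-B. Chen, V. Issa and J.-C. Mourrat, Free energy of non-convex multi-species spin glasses with centered Ising spins, arXiv:2606.16636, 2026.
\bibitem{cherrier} R. Cherrier, D. S. Dean and A. Lef\`evre, The role of the interaction matrix in mean-field spin glasses, {\it Phys. Rev. E} 67, 046112, 2003.
\bibitem{cordero} D. Cordero-Erausquin, On matrix-valued log-concavity and related Pr\'ekopa and Brascamp--Lieb inequalities, {\it Adv. Math.} 351, 96--116, 2019.
\bibitem{fmww} Z. Fan, T. Misiakiewicz, L. Wang and G. G. Wen, Dynamical mean-field limit and replica-symmetric free energy for the orthogonally-invariant SK model, arXiv:2607.10102, 2026.
\bibitem{fanwu} Z. Fan and Y. Wu, The replica-symmetric free energy for Ising spin glasses with orthogonally invariant couplings, arXiv:2105.02797, 2021.
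\bibitem{gromov} M. Gromov and V. D. Milman, A topological application of the isoperimetric inequality, {\it Amer. J. Math.} 105, 843--854, 1983.
\bibitem{gm} A. Guionnet and M. Ma\"ida, A Fourier view on the $R$-transform and related asymptotics of spherical integrals, {\it J. Funct. Anal.} 222, 435--490, 2005.
\bibitem{ho} F.-H. Ho, Convergence of the free energy of vector spin glasses with non-convex interactions, arXiv:2609.39307, 2026.
\bibitem{mpr} E. Marinari, G. Parisi and F. Ritort, Replica field theory for deterministic models. II. A non-random spin glass with glassy behaviour, {\it J. Phys. A} 27, 7647, 1994.
\bibitem{mourrat} J.-C. Mourrat, Nonconvex interactions in mean-field spin glass models, {\it Probab. Math. Phys.} 2, 281--339, 2021.
\bibitem{oai} OpenAI, All-temperature pressure for orthogonally invariant Ising spin glasses, preprint, {\tt github.com/openai/math}, September 2026.
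\bibitem{panchenko} D. Panchenko, {\it The Sherrington--Kirkpatrick Model}, Springer, 2013.
\bibitem{multi} D. Panchenko, The free energy in a multi-species Sherrington--Kirkpatrick model, {\it Ann. Probab.} 43, 3494--3513, 2015.
\bibitem{raufi} H. Raufi, Log concavity for matrix-valued functions and a matrix-valued Pr\'ekopa theorem, arXiv:1311.7343, 2013.
\end{thebibliography}

\end{document}
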